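\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\VAC}{\mathsf{VAC}^0}
\newcommand{\ACC}{\mathsf{ACC}^0}

\title{Factors of Bounded Depth Circuits over Small Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chou, Kumar and Solomon~\cite{CKS18} proved that, in characteristic zero, a degree $d$ factor of a bounded depth circuit of size $s$ has a bounded depth circuit of size $\poly(s)\cdot d^{O(\sqrt d)}$. Bhattacharjee et al.~\cite{BKRa,BKRb} improved the size to $\poly(s)$. They also extended the result to finite fields of polynomially large size, for factors whose multiplicity is prime to the characteristic. This leaves the question of whether bounded depth circuits are closed under taking factors over every field.

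We show that they are not. Over $\F_2$, there is a squarefree polynomial with a depth-$3$ circuit of size $O(d^6)$ that has an irreducible factor of degree $d$ requiring size $2^{\Omega(d^{1/\Gamma})}$ at product-depth $\Gamma$, for every $\Gamma$. For constant $\Gamma$ this is optimal up to a factor of $O(\log d)$ in the exponent.

We complement the lower bound with the following results, for factors of multiplicity prime to the characteristic.
\begin{itemize}
\item Over every finite field $\F_q$, the factors of a bounded depth circuit of size $s$ have circuits of any size $S\ge s^{C}$, for a suitable constant $C$, and depth $O(1+\log s/\log(q\log S))$. Over $\F_2$ this is optimal throughout the range of $S$. In particular, the depth needed for polynomial size is $\Theta(\log s/\log\log s)$.
\item Over every fixed finite field, the irreducible factors of small bounded depth circuits are exactly the irreducible polynomials that have such circuits over an extension of logarithmic degree. Closure fails over every finite field unless Majority is in $\ACC$.
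\end{itemize}
The proofs combine Ben-Or's interpolation, carried out at indeterminate points, with the approximation method of Razborov and Smolensky.
\end{abstract}

\section{Introduction}

Can a polynomial be easy to compute while one of its factors is hard? For general arithmetic circuits of polynomial degree in characteristic zero, Kaltofen~\cite{Kal89} showed that it cannot. The same question for circuits of bounded depth appears in the survey of Shpilka and Yehudayoff~\cite{SY10}. It asks whether the following class is closed under taking factors.

\begin{definition}[$\VAC$]
A family $\{f_n\}$ of polynomials over a field $\F$ is in $\VAC_\F$ if it is computed by arithmetic circuits over $\F$ of size $\poly(n)$ and depth $O(1)$.
\end{definition}

Dvir, Shpilka and Yehudayoff~\cite{DSY09} and Oliveira~\cite{Oli16} treated polynomials of bounded individual degree. Chou, Kumar and Solomon~\cite[Theorem~2.1]{CKS18} removed that restriction, at a cost that depends on the degree of the factor. They showed that, in characteristic zero, if an $n$-variate polynomial of degree $r$ has a circuit of size $s$ and depth $\Delta$, then each irreducible factor of degree $d$ has a circuit of depth $\Delta+O(1)$ and size $\poly(s,r,n)\cdot d^{O(\sqrt d)}$. Allowing more depth lowers the exponent $\sqrt d$, so that factors of degree $\log^a n$ have polynomial size circuits of depth $O(\Delta+a)$.

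Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi and Saraf~\cite{BKRa} then removed the term $d^{O(\sqrt d)}$ altogether. Thus $\VAC_\F$ is closed under taking factors in characteristic zero.

\subsection{The Size of the Field}

In characteristic $p$, the known closure theorem has two further restrictions~\cite{BKRb}. The first is that if a factor $f$ has multiplicity $p^\ell e$ with $p\nmid e$, then one obtains a circuit only for $f^{p^\ell}$. The second is that the field must have at least $(srn)^c$ elements, for some constant $c$.

This paper is about the second restriction. For circuits of unbounded depth it is harmless, since one can work in an extension of logarithmic degree and simulate that extension over the base field. At bounded depth the simulation runs into product gates of large fan-in. We show that, over $\F_2$, no method avoids this difficulty, and we determine what it costs in size and in depth.

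\section{Results and Prior Work}

\subsection{Factors over $\F_2$}

The \emph{product-depth} of a circuit is the largest number of product gates on a path. Our main result is the following.

\begin{theorem}\label{thm:main}
For every power of two $d\ge 16$, there are polynomials $P$ and $f$ with integer coefficients, in $O(d^2)$ variables, with the following properties.
\begin{enumerate}
\item $P$ has a depth-$3$ circuit of size $O(d^6)$ in which all constants are $\pm1$.
\item Over every field, $P$ is squarefree and $f$ is an irreducible factor of $P$ of degree $d$.
\item For every $\Gamma\ge1$, a circuit over $\F_2$ of product-depth $\Gamma$ that computes $f$, or any positive power of $f$, has at least $2^{(d/10)^{1/\Gamma}-4}$ product gates.
\end{enumerate}
In particular, $\VAC_{\F_2}$ is not closed under taking factors.
\end{theorem}

\begin{remark}
The lower bound also holds for circuits with constants from $\Z$, or from the ring of rationals with odd denominator, because such circuits can be reduced modulo $2$. So even in characteristic zero, the closure theorem of~\cite{BKRa} needs division by $2$.
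\end{remark}

\paragraph*{Comparison with~\cite{CKS18} and~\cite{BKRa,BKRb}.}
\begin{itemize}
\item {\bf Dependence on the degree.} The bounds of~\cite{CKS18} are exponential in a power of $d$ that decreases with the depth. In characteristic zero this dependence can be removed~\cite{BKRa}. Over $\F_2$ it is necessary. For instance, take $d=\Theta(\log^a s)$ in Theorem~\ref{thm:main}. Circuits of size $\poly(s)$ and constant product-depth for the factor must then have product-depth at least $a$.
\item {\bf Multiplicity.} The factor in Theorem~\ref{thm:main} has multiplicity one. The obstruction is therefore separate from the problem of taking $p$-th roots, and it persists if, as in~\cite{BKRa,BKRb}, one is content with a power of the factor.
\end{itemize}

The hardness of $f$ comes from the lower bound for Majority of Razborov and Smolensky~\cite{Raz87,Smo87,Smo93}, which is well known to apply to arithmetic circuits over $\F_2$ (see~\cite[Section~7.1]{KS15}). What is new here is that a polynomial with this hardness divides a small depth-$3$ circuit, and that the resulting bounds for factoring are tight.

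\subsection{Factors over Arbitrary Finite Fields}

We next give a closure theorem with no assumption on the size of the field.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ for which the following holds. Let $\F_q$ be a finite field of characteristic $p$. Let $P\in\F_q[\vx]$ be a polynomial of degree $r\ge1$ in $n$ variables with a circuit of size $s$ and depth $\Delta\ge1$, and put $N=\max(srn,2)$. Let $f$ be an irreducible factor of $P$ of multiplicity $p^\ell e$, where $p\nmid e$. Then, for every $S\ge N^C$, the polynomial $f^{p^\ell}$ has a circuit over $\F_q$ of size at most $S$ and depth
\[
O\left(\Delta\cdot\left(1+\frac{\log N}{\log(q\log S)}\right)\right).
\]
\end{theorem}

For example, if $q\ge N^{\varepsilon}$, we get polynomial size and depth $O(\Delta/\varepsilon)$. So closure at bounded depth needs only $N^\varepsilon$ field elements, for any fixed $\varepsilon>0$. Over $\F_2$, the upper and lower bounds meet.

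\begin{corollary}\label{cor:tight}
The following hold over $\F_2$.
\begin{enumerate}
\item Fix $\Delta\ge3$. Let $D(s,S)$ be the least depth at which size $S$ suffices for all irreducible factors of odd multiplicity of circuits of size at most $s$ and depth at most $\Delta$. Then, for large $s$ and every $S\ge s^{C(\Delta+2)}$,
\[
D(s,S)=\Theta\left(1+\frac{\log s}{\log\log S}\right).
\]
\item Fix $\Gamma\ge1$. In the setting of Theorem~\ref{thm:upper}, every irreducible factor of degree $d$ and odd multiplicity has a circuit of product-depth $\Gamma$ and size $N^{O(d^{1/\Gamma})}$. For the factor in Theorem~\ref{thm:main}, the least size at product-depth $\Gamma$ lies between $2^{\Omega(d^{1/\Gamma})}$ and $2^{O(d^{1/\Gamma}\log d)}$.
\end{enumerate}
\end{corollary}

The upper bound in the second item comes from depth reduction, which applies to every polynomial with a small circuit. Up to a logarithmic factor in the exponent, then, dividing a depth-$3$ circuit over $\F_2$ gives a polynomial no advantage over having a small circuit of unrestricted depth.

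Over any finite field, we can say exactly which polynomials arise as factors.

\begin{theorem}\label{thm:characterization}
Fix a finite field $\F_q$ of characteristic $p$, and let $\{f_n\}$ be a family of irreducible polynomials over $\F_q$. The following are equivalent.
\begin{enumerate}
\item There is a family $\{P_n\}$ of nonzero polynomials in $\VAC_{\F_q}$, possibly in additional variables, such that $f_n$ divides $P_n$ with multiplicity prime to $p$.
\item The polynomial $f_n$ has a circuit of size $\poly(n)$ and depth $O(1)$ over an extension of $\F_q$ of degree $O(\log n)$.
\end{enumerate}
\end{theorem}

For $q>2$, our lower bound is conditional on a standard conjecture in Boolean complexity.

\begin{theorem}\label{thm:conditional}
Fix a finite field $\F_q$. If Majority is not in nonuniform $\ACC$, then some family of squarefree polynomials with polynomial size depth-$3$ circuits over $\F_q$ has a family of irreducible factors that is not in $\VAC_{\F_q}$.
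\end{theorem}

\subsection{The Limits of These Results}

We do not know how to make Theorem~\ref{thm:conditional} unconditional for any $q>2$. Product gates over $\F_q$ can count modulo $q-1$, so the approximation method does not apply to them~\cite{KS15}. We also leave open the problem of passing from $f^{p^\ell}$ to $f$.

Finally, Theorem~\ref{thm:main} rules out polynomial size at bounded depth, but it is consistent with the weaker bound $\poly(s,r,n)\cdot d^{O(\sqrt d)}$ of~\cite{CKS18}. We do not know whether that bound holds over $\F_2$ when $d$ is very small compared to $s$.

\section{Proof Overview}

\paragraph*{Proof sketch of Theorem~\ref{thm:main}.}
Ben-Or observed that the elementary symmetric polynomials have small depth-$3$ circuits over large fields (see~\cite{SW01}). They are the coefficients of $\prod_i(T+x_i)$, and can be recovered from its values at distinct points. The field $\F_2$ has too few points, so we use fresh variables $t_0,\ldots,t_k$ as the points. The interpolation formula then has denominators $t_j-t_i$. Clearing them gives a depth-$3$ circuit for $V(\vt)\cdot f(\vx,\vt)$, where $V$ is the Vandermonde polynomial and $f(\vx,\mathbf 0)$ is the elementary symmetric polynomial of degree $d$. The identity behind this step is classical~\cite[Section~I.3]{Mac95}. Bhargava, Hu and Shaaban~\cite{BHS26} recently used it to obtain dense factors of sparse polynomials.

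For $k\geq 2$, the cofactor $V$ vanishes at every point over $\F_2$. This allows the product to be easy even though $f$ is hard as a Boolean function. When $d$ is a power of two, $f(\vx,\mathbf 0)$ computes one bit of the Hamming weight of $\vx$. For a suitable number $n=\Theta(d^2)$ of variables, this bit equals Majority on most inputs. Approximating it therefore takes degree $\Omega(\sqrt n)=\Omega(d)$. On the other hand, a circuit of size $S$ and product-depth $\Gamma$ can be approximated in degree $O(\log S)^\Gamma$.

\paragraph*{Proof sketch of Theorem~\ref{thm:upper}.}
We apply the closure theorem of~\cite{BKRb} over an extension of degree $O(\log N)$, and break each product gate into a tree of fan-in $b$. A product of $b$ elements of the extension can be simulated over $\F_q$ in three layers. We use interpolation when $q$ is large, and expand the product in full when $q$ is small. One of the two methods allows $b=(q\log S)^{\Omega(1)}$.

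\paragraph*{Proof sketch of Theorems~\ref{thm:characterization} and~\ref{thm:conditional}.}
Clearing denominators works for any computation over an extension field, and turns its output into a factor of a circuit over $\F_q$. This gives the new direction of Theorem~\ref{thm:characterization}. For Theorem~\ref{thm:conditional}, we choose the parameters so that $f(\vx,\mathbf 0)$ is exactly Majority on Boolean inputs.

\section{Preliminaries}

\subsection{Notations}
\begin{itemize}
\item Boldface letters denote tuples of variables. Logarithms are to base $2$.
\item $e_d(\vx)$ is the sum of all multilinear monomials of degree $d$ in $\vx$, and $h_a(\vt)$ is the sum of all monomials of degree $a$ in $\vt$. Thus $e_0=h_0=1$.
\item For $\vx\in\{0,1\}^n$, the Hamming weight of $\vx$ is $|\vx|$. For $n=2m-1$, the function $\MAJ_n$ is $1$ if $|\vx|\ge m$, and $0$ otherwise.
\item $\ACC$ is the class of Boolean functions with polynomial size, constant depth circuits made of AND, OR, NOT and $\mathrm{MOD}_M$ gates, for some fixed $M$.
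\end{itemize}

\subsection{Arithmetic Circuits}

A circuit over $\F$ is a directed acyclic graph whose leaves are variables or constants. A sum gate computes an $\F$-linear combination of its children, and a product gate computes their product. Fan-in is unbounded. The size is the number of wires, and the depth is the length of a longest path. A circuit of size $s$ and depth $\Delta\geq 1$ involves at most $s$ variables and computes a polynomial of degree at most $s^\Delta$.

\subsection{Closure over Large Fields and Depth Reduction}

We use the next two results without proof. Both are needed only for upper bounds, and not for Theorem~\ref{thm:main}.

\begin{theorem}[{\cite[Theorem~5.1]{BKRb}}]\label{thm:large}
There is an absolute constant $c$ for which the following holds. Let $\K$ be a finite field of characteristic $p$ with $|\K|\ge(srn)^c$. Let $P\in\K[\vx]$ be a polynomial of degree $r$ in $n$ variables with a circuit of size $s$ and depth $\Delta$. If $g$ is an irreducible factor of $P$ of multiplicity $p^\ell e$ with $p\nmid e$, then $g^{p^\ell}$ has a circuit over $\K$ of size $\poly(s,r,n)$ and depth $\Delta+O(1)$.
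\end{theorem}

\begin{theorem}[\cite{AV08,Koi12,Tav15}, in the form stated in~\cite{CKS18}]\label{thm:reduction}
Fix $\Gamma\ge1$. Over any field, an $n$-variate polynomial of degree $d$ with a circuit of size $\sigma$ has a circuit of size $(\sigma nd)^{O(d^{1/\Gamma})}$ with $2\Gamma$ alternating layers, and hence of product-depth $\Gamma$.
\end{theorem}

\subsection{Approximation by Low Degree Polynomials}

The following two lemmas are standard. We include the proofs to fix the constants.

\begin{lemma}[Razborov~\cite{Raz87}]\label{lem:razborov}
Let $\Psi$ be a circuit over $\F_2$ in $n$ variables, with $S\ge1$ product gates and product-depth $\Gamma$. Then some polynomial of degree at most $(\log S+4)^\Gamma$ agrees with $\Psi$ on at least a $7/8$ fraction of $\F_2^n$.
\end{lemma}

\begin{proof}
Put $L=\lceil\log(8S)\rceil\le\log S+4$. Replace each product gate $\prod_i g_i$ by
\[
\prod_{j=1}^{L}\Big(1+\sum_i \rho_{ij}(1+g_i)\Big),
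\]
where the $\rho_{ij}\in\F_2$ are independent and uniform. The new circuit has degree at most $L^\Gamma$.

Fix an input and a product gate, and suppose that the children of the gate take their correct values. If they all equal $1$, the replacement equals $1$. Otherwise each of its $L$ factors vanishes independently with probability $1/2$. So the replacement is wrong with probability at most $2^{-L}$. By a union bound, the output is wrong with probability at most $S2^{-L}\le1/8$. Averaging over the inputs gives a choice of the $\rho_{ij}$ with the required agreement.
\end{proof}

\begin{lemma}[Smolensky~\cite{Smo87,Smo93}]\label{lem:smolensky}
Let $n=2m-1$. A polynomial over $\F_2$ of degree at most $D$ agrees with $\MAJ_n$ on at most a $1/2+D/\sqrt n$ fraction of $\F_2^n$.
\end{lemma}

\begin{proof}
Let $g$ be the polynomial, and let $W$ be the set on which it agrees with $\MAJ_n$. On the ball $\{|\vx|\le m-1\}$, every function agrees with a polynomial of degree at most $m-1$. Indeed, the evaluation matrix of the multilinear monomials of degree at most $m-1$ on this ball is triangular with unit diagonal. Complementing the inputs gives the same statement for the ball $\{|\vx|\ge m\}$.

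Hence every function on $\F_2^n$ can be written as $u+\MAJ_n\cdot v$ with $\deg u,\deg v\le m-1$. On $W$ it equals $u+gv$, which has degree at most $m-1+D$. Comparing dimensions, and using $\binom ni\le 2^n/\sqrt n$, we obtain
\[
|W|\le\sum_{i\le m-1+D}\binom ni\le 2^{n-1}+D\cdot\frac{2^n}{\sqrt n}.\qedhere
\]
\end{proof}

We also use Lucas' theorem in the following form. For a prime $p$ and $d=p^a$,
\begin{equation}\label{eq:lucas}
e_d(\vx)=\binom{|\vx|}{d}\equiv\left\lfloor\frac{|\vx|}{d}\right\rfloor\pmod p
\qquad\text{for all }\vx\in\{0,1\}^n.
\end{equation}

\section{A Depth-$3$ Circuit with a Hard Factor}

In this section we prove Theorem~\ref{thm:main}. Let $1\le d<n$ and $k=n-d$, and take variables $\vx=(x_1,\ldots,x_n)$ and $\vt=(t_0,\ldots,t_k)$. Put
\[
V(\vt)=\prod_{0\le i<j\le k}(t_j-t_i),
\]
and let $V_j(\vt)$ be the product of those factors of $V$ that do not involve $t_j$. Define
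\begin{align*}
P_{n,d}(\vx,\vt)&=\sum_{j=0}^k(-1)^{k-j}\,V_j(\vt)\prod_{i=1}^n(t_j+x_i),\\
f_{n,d}(\vx,\vt)&=\sum_{a=0}^d e_{d-a}(\vx)\,h_a(\vt).
\end{align*}
The first expression is a sum of $k+1\le n$ products, each of at most $n^2$ linear forms in two variables. It is therefore a depth-$3$ circuit of size $O(n^3)$ with constants $\pm1$. The polynomial $f_{n,d}$ is homogeneous of degree $d$, and
\begin{equation}\label{eq:specialize}
f_{n,d}(\vx,\mathbf 0)=e_d(\vx).
\end{equation}

\begin{lemma}\label{lem:identity}
We have $P_{n,d}=V\cdot f_{n,d}$ in $\Z[\vx,\vt]$.
\end{lemma}

\begin{proof}
For $m\ge0$, let $A_m=\sum_{j=0}^k(-1)^{k-j}V_j\,t_j^m$. This is the expansion along the last column of the determinant whose rows are $(1,t_j,\ldots,t_j^{k-1},t_j^m)$ for $0\le j\le k$. If $m<k$, two columns coincide and $A_m=0$.

For the other values of $m$, we use the partial fraction expansion
\[
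\prod_{j=0}^k\frac1{1-t_jz}=\sum_{j=0}^k\frac{t_j^k}{\prod_{i\ne j}(t_j-t_i)}\cdot\frac1{1-t_jz}.
\]
The coefficient of $z^a$ gives $h_a(\vt)=\sum_j t_j^{k+a}/\prod_{i\ne j}(t_j-t_i)$. Since $V=(-1)^{k-j}V_j\prod_{i\ne j}(t_j-t_i)$, we get $A_{k+a}=V\cdot h_a(\vt)$. Finally, $\prod_i(t_j+x_i)=\sum_{m=0}^n e_{n-m}(\vx)\,t_j^m$, so
\[
P_{n,d}=\sum_{m=0}^n e_{n-m}(\vx)\,A_m=V\cdot\sum_{a=0}^d e_{d-a}(\vx)\,h_a(\vt).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:irreducible}
Over every field, $f_{n,d}$ is irreducible and $P_{n,d}$ is squarefree.
\end{lemma}

\begin{proof}
The factors of a homogeneous polynomial are homogeneous. So, by~\eqref{eq:specialize}, a nontrivial factorization of $f_{n,d}$ gives a factorization $e_d=gg'$ with $g$ and $g'$ homogeneous of positive degree. As $e_d$ is multilinear, $g$ and $g'$ use disjoint sets of variables. Let $X$ be the set of variables used by $g$. Then every monomial of $e_d$ contains exactly $\deg g$ variables from $X$.

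Choose $x_i\in X$ and $x_j\notin X$. Since $1\le d<n$, some monomial of $e_d$ contains $x_i$ and not $x_j$. Replacing $x_i$ by $x_j$ gives another monomial of $e_d$ with fewer variables from $X$, which is a contradiction. Thus $f_{n,d}$ is irreducible.

The other factors of $P_{n,d}$ are the linear forms $t_j-t_i$. These are pairwise non-proportional and, unlike $f_{n,d}$, do not involve $\vx$. So $P_{n,d}$ is squarefree.
\end{proof}

It remains to choose $n$ and prove the lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d\ge16$ be a power of two, and put
\[
K=d/8-1,\qquad m=Kd,\qquad n=2m-1=d^2/4-2d-1.
\]
Then $K$ is odd, and $d<d^2/9\le n\le d^2/4$. Take $P=P_{n,d}$ and $f=f_{n,d}$. The first two items follow from the definition of $P$ and from Lemmas~\ref{lem:identity} and~\ref{lem:irreducible}. We prove the third.

\paragraph*{Comparing with Majority.}
If $m-d\le|\vx|<m$, then $\lfloor|\vx|/d\rfloor=K-1$ is even. If $m\le|\vx|<m+d$, then $\lfloor|\vx|/d\rfloor=K$ is odd. By~\eqref{eq:lucas}, $e_d(\vx)=\MAJ_n(\vx)$ over $\F_2$ in both cases. Any other weight is at distance more than $d$ from $n/2$. By Chebyshev's inequality, the inputs of such weights form a fraction at most $n/(4d^2)\le1/16$ of $\F_2^n$.

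\paragraph*{Approximating a circuit for the factor.}
Suppose that a circuit over $\F_2$ with $S$ product gates and product-depth $\Gamma$ computes a positive power of $f$. We have $S\ge1$, as $\deg f>1$. Set $\vt=\mathbf 0$. By~\eqref{eq:specialize}, the resulting circuit agrees with $e_d$ everywhere on $\F_2^n$, because taking a positive power does not change an element of $\F_2$.

By Lemma~\ref{lem:razborov}, some polynomial of degree $D\le(\log S+4)^\Gamma$ agrees with $e_d$ on at least a $7/8$ fraction of the inputs. It then agrees with $\MAJ_n$ on at least a $7/8-1/16=13/16$ fraction. Lemma~\ref{lem:smolensky} gives
\[
(\log S+4)^\Gamma\ge D\ge\frac5{16}\sqrt n\ge\frac{5d}{48}\ge\frac d{10}.
\]
Hence $S\ge2^{(d/10)^{1/\Gamma}-4}$.
\end{proof}

\begin{remark}
The polynomial $yV-P=V\cdot(y-f)$ also has a depth-$3$ circuit of size $O(d^6)$. So the same lower bound holds for roots, which are the special case studied first in~\cite{DSY09,CKS18}.
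\end{remark}

\section{From Large Fields to Small Fields}

In this section we prove Theorem~\ref{thm:upper} and Corollary~\ref{cor:tight}. Simulating an extension field coordinate by coordinate is a standard technique (see, for example,~\cite{HY11}). We need a version that controls the depth.

\begin{lemma}\label{lem:descent}
Let $k,b\ge2$. Suppose that $g\in\F_q[\vx]$ has a circuit over $\F_{q^k}$ of size $\sigma$ and depth $D$. Then $g$ has a circuit over $\F_q$ of depth $O(D(1+\log\sigma/\log b))$ and size $O(\sigma bk^{b+1})$. If $q>b(k-1)$, the size can instead be taken to be $O(\sigma b^2k^2)$.
\end{lemma}

\begin{proof}
Replace each product gate of fan-in $m>b$ by a tree of product gates of height $\lceil\log_b m\rceil$, in which every fan-in is between $2$ and $b$. The circuit now has at most $2\sigma$ wires and depth $O(D(1+\log\sigma/\log b))$.

Write $\F_{q^k}=\F_q(\theta)$. Each gate computes a polynomial $\sum_{j<k}a_j(\vx)\theta^j$ with $a_j\in\F_q[\vx]$, and we compute its coordinates $a_0,\ldots,a_{k-1}$. The coordinates of a leaf are variables or constants. The coordinates of a sum gate are $\F_q$-linear combinations of those of its children, at a cost of $k^2$ wires for each original wire. For a product gate with $u\le b$ children, we have two methods.

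\paragraph*{Full expansion.}
Form the $k^u$ products obtained by choosing one coordinate from each child. Each coordinate of the result is an $\F_q$-linear combination of these products. This takes two layers and $(u+k)k^u=O(bk^{b+1})$ wires.

\paragraph*{Interpolation.}
Suppose that $q>b(k-1)$. Associate with the $i$-th child the polynomial $A_i(T)=\sum_{j<k}a_{ij}(\vx)T^j$, where the $a_{ij}$ are its coordinates. The product $A=\prod_iA_i$ has degree at most $b(k-1)$ in $T$, and the gate computes $A(\theta)$.

A layer of sums evaluates every $A_i$ at $b(k-1)+1$ distinct points of $\F_q$. A layer of products then evaluates $A$ at these points. The coefficients of $A$, and hence the coordinates of $A(\theta)$, are $\F_q$-linear combinations of these values. This takes three layers and $O(b^2k^2)$ wires.

\medskip
With either method, each gate is replaced by at most three layers. Since $g$ has coefficients in $\F_q$, it is the coordinate $a_0$ of the output.
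\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $c$ be the constant in Theorem~\ref{thm:large}, and let $k\ge1$ be the least integer with $q^k\ge N^c$. Then $k\le(c+1)\log N$. Put $\K=\F_{q^k}$.

\paragraph*{A circuit over the extension.}
Since $\F_q$ is perfect, $f$ is a product of at most $r$ distinct irreducible polynomials over $\K$. Coprimality is preserved under field extension, so each of them has multiplicity $p^\ell e$ in $P$. Apply Theorem~\ref{thm:large} to each one and multiply the results. This gives a circuit over $\K$ for $f^{p^\ell}$ of size $\sigma=N^{O(1)}$ and depth $\Delta+O(1)$. If $k=1$ we are done. So assume that $k\ge2$, and hence that $q<N^c$.

\paragraph*{Choosing the fan-in.}
Put $\lambda=\log S\ge C\log N$. If $C$ is large enough, then $\lambda\ge256$ and $k\le\lambda$. We apply Lemma~\ref{lem:descent} in one of two ways.
\begin{itemize}
\item If $q\ge\lambda^2$, take $b=\lfloor\sqrt q\rfloor$. Then $b(k-1)<\sqrt q\cdot\lambda\le q$. The resulting size is $O(\sigma qk^2)=N^{O(1)}$, which is at most $S$ if $C$ is large enough.
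\item If $q<\lambda^2$, take $b=\lfloor\sqrt\lambda\rfloor$. For $\lambda\ge256$ we have $\log\lambda\le\sqrt\lambda/2$, so $k^b\le\lambda^{\sqrt\lambda}\le S^{1/2}$. Also $b\le S^{1/4}$. The resulting size is $O(\sigma k)\cdot S^{3/4}$, which is at most $S$ if $C$ is large enough.
\end{itemize}
In both cases $\log b=\Omega(\log(q\lambda))$. Since $\log\sigma=O(\log N)$, the depth is as claimed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
For the first item, a circuit of size at most $s$ and depth at most $\Delta$ has $N\le s^{\Delta+2}$. So the upper bound is Theorem~\ref{thm:upper} with $q=2$ and $\ell=0$.

For the lower bound, choose a power of two $d=\Theta(s^{1/6})$ such that the circuit in Theorem~\ref{thm:main} has size at most $s$. If the factor has a circuit of size $S$ and depth $D$, then $D\ge1$ and $(\log S+4)^D\ge d/10$. Hence $D=\Omega(1+\log s/\log\log S)$.

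For the second item, Theorem~\ref{thm:upper} gives the factor a circuit of size $N^C$, and we apply Theorem~\ref{thm:reduction} to this circuit. For the polynomials of Theorem~\ref{thm:main} we have $N=d^{O(1)}$, and the lower bound is the third item of that theorem.
\end{proof}

\section{Factors over Other Finite Fields}

\begin{proof}[Proof of Theorem~\ref{thm:characterization}]
Suppose that the first condition holds. Then $P_n$ has polynomially bounded degree and number of variables. The first step in the proof of Theorem~\ref{thm:upper}, with $\ell=0$, gives the circuit required by the second condition.

Conversely, suppose that $f=f_n$ has a circuit of size $\poly(n)$ and depth $O(1)$ over $\K=\F_q(\theta)$, where $\K$ has degree $k=O(\log n)$ over $\F_q$.

\paragraph*{Replacing $\theta$ by a variable.}
Write each constant in the circuit as a polynomial in $\theta$ of degree less than $k$, and replace $\theta$ by a new variable $T$. A constant on a wire now becomes an explicit multiplication by a polynomial in $T$. We obtain a circuit over $\F_q$ of size $\poly(n)$ and depth $O(1)$ for a polynomial
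\[
F(\vx,T)=\sum_{j=0}^RF_j(\vx)\,T^j,\qquad R\le\poly(n),
\]
with $F(\vx,\theta)=f(\vx)$. Let $\pi:\K\to\F_q$ be an $\F_q$-linear map with $\pi(1)=1$. Applying $\pi$ to the coefficients of this identity gives
\[
f=\sum_{j=0}^R\pi(\theta^j)\,F_j.
\]

\paragraph*{Interpolating at powers of a variable.}
Let $u$ be another variable, and let $M=(u^{ij})_{0\le i,j\le R}$. This is the Vandermonde matrix of the distinct elements $1,u,\ldots,u^R$, so $W(u)=\det M$ is a nonzero polynomial. The matrix $M$ maps the vector $(F_j)_j$ to the vector $(F(\vx,u^i))_i$. Multiplying by the adjugate of $M$, we find
\[
W(u)\cdot f(\vx)=\sum_{i=0}^RB_i(u)\,F(\vx,u^i),
\]
where each $B_i\in\F_q[u]$ has degree at most $R^3$. A univariate polynomial of degree $\poly(n)$ has a depth-$2$ circuit of size $\poly(n)$. So the right hand side has a circuit over $\F_q$ of size $\poly(n)$ and depth $O(1)$.

Since $f$ is a nonconstant polynomial in $\vx$, it does not divide $W(u)$. It therefore has multiplicity one in $P_n=W(u)f(\vx)$.
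\end{proof}

The last proof uses the known simulation of arithmetic circuits over a fixed finite field by Boolean circuits with modular gates~\cite{AAD00,KS15}.

\begin{proof}[Proof of Theorem~\ref{thm:conditional}]
Let $p$ be the characteristic. For $a\ge1$, put $d=p^a$ and $n=2d-1$. The polynomial $P_{n,d}$ has a depth-$3$ circuit of size $O(n^3)$. By Lemmas~\ref{lem:identity} and~\ref{lem:irreducible}, it is squarefree and has $f_{n,d}$ as an irreducible factor. By~\eqref{eq:lucas} and~\eqref{eq:specialize},
\[
f_{n,d}(\vx,\mathbf 0)=\MAJ_n(\vx)\qquad\text{for all }\vx\in\{0,1\}^n.
\]

Suppose that these factors have circuits over $\F_q$ of polynomial size and constant depth. Set $\vt=\mathbf 0$, take Boolean values for $\vx$, and encode the value of each gate by a constant number of bits. For a sum gate, each coordinate of the value over $\F_p$ is a sum modulo $p$. A product gate is zero if one of its children is zero. Otherwise its discrete logarithm is the sum, modulo $q-1$, of the discrete logarithms of its children.

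Each gate can thus be simulated in constant depth and polynomial size with AND, OR, NOT and $\mathrm{MOD}_{p(q-1)}$ gates. This gives $\ACC$ circuits for Majority on $2p^a-1$ bits, for every $a$. Padding with constants handles the other input lengths, and so Majority is in $\ACC$.
\end{proof}

\end{document}
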